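\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Local and global stability]{Local stability implies global stability for the Mackey--Glass and Lasota--Wazewska equations with decreasing feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $x'(t)=-\delta x(t)+g(x(t-h))$ with a decreasing nonlinearity $g$ and equilibrium $\kappa$. Let $\alpha=|g'(\kappa)|/\delta$ and assume that $g'g'''\le\frac{\alpha+2}{\alpha+1}(g'')^2$. We prove, for all $\delta,h>0$, that $\kappa$ is globally asymptotically stable whenever the linearized equation is exponentially stable. This gives the exact threshold of global stability for the Lasota--Wazewska equation and for the Mackey--Glass equation with decreasing feedback. The proof is not computer-assisted.
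\end{abstract}

\maketitle

\section{Introduction and main result}

This paper determines the threshold of global stability for a family of equations
\begin{equation}\label{eq}
x'(t)=-\delta x(t)+g(x(t-h)),\qquad \delta,h>0 .
\end{equation}
As Section 3 shows, the family contains two classical models of blood cell production: the Mackey--Glass equation \cite{mg} with $g(x)=b/(1+x^n)$, and the Lasota--Wazewska equation \cite{wl} with $g(x)=be^{-\gamma x}$.

To motivate the hypotheses, we first recall what is known. For $\delta=0$, the $3/2$-theorems of Wright and Yorke were unified in \cite{yw} by comparing the nonlinearity with a M\"obius function. Such a comparison is available when the Schwarzian $Sg=g'''/g'-\frac32(g''/g')^2$ is negative \cite{lprtt}. Wright's conjecture, that for his equation $3/2$ can be replaced by the local stability bound $\pi/2$, was proved with computer assistance \cite{bckn,bj}. For decreasing nonlinearities with $Sg<0$, the bound $37/24$ was reached in \cite{dhkt}, also by computer.

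Now let $\delta>0$, let $\kappa$ be an equilibrium with $g'(\kappa)<0$, and put $\alpha=|g'(\kappa)|/\delta$. The linearization at $\kappa$ is exponentially stable if and only if
\begin{equation}\label{las}
\alpha\le1,\qquad\text{or}\qquad \alpha>1\ \text{ and }\ \delta h<\tau_0(\alpha):=\frac{\arccos(-1/\alpha)}{\sqrt{\alpha^2-1}} .
\end{equation}
The counterpart of the $3/2$-theorem is due to Liz, Tkachenko and Trofimchuk.

\begin{theorem}[{\cite[Section 2]{ltt}}]\label{old}
Let $g\in C^3(\R)$ be bounded below, with $g'<0$, $Sg\le0$ and $g''(\kappa)>0$. If $e^{-\delta h}>\alpha\ln\frac{\alpha^2+\alpha}{\alpha^2+1}$, then $\kappa$ attracts all solutions of \eqref{eq}.
\end{theorem}

This condition is optimal for variable delays, but it is strictly stronger than \eqref{las} for every $\alpha>1$. As $\alpha\downarrow1$ it allows $\delta h$ of order $|\ln(\alpha-1)|$. This was improved to $(\alpha-1)^{-1/8}$ in \cite{ltr}, whereas $\tau_0(\alpha)$ is of order $(\alpha-1)^{-1/2}$. Conjecture 2.1 of \cite{ltt} predicts that local stability is enough, in particular for the two models above. We prove this for both of them.

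Our starting point is to compare the nonlinearity with the power $x^{-\alpha}$ instead of a M\"obius function. We assume the following.
\begin{enumerate}
\item[\bf(H1)] $g\in C^3((0,\infty))$ is positive and bounded, and $g'<0$.
\item[\bf(H2)] $g'g'''\le\frac{\alpha+2}{\alpha+1}(g'')^2$. Equivalently, $|g'|^{-1/(\alpha+1)}$ is convex.
\end{enumerate}
The next lemma takes the place of \cite[Lemma 2.1]{lprtt}.

\begin{lemma}\label{el}
Let $f$ satisfy $f'<0$ and {\bf(H2)} on an interval containing $1$, with $f(1)=1$, $f'(1)=-\alpha$, $f''(1)=\alpha(\alpha+1)$. Then $f>0$, and $E(x):=-xf'(x)/f(x)\le\alpha$ for $x>0$.
\end{lemma}

\begin{proof}
The function $H=(|f'|/\alpha)^{-1/(\alpha+1)}$ is convex and $H(1)=H'(1)=1$. Hence $H\ge x$, so $f\ge x^{-\alpha}$ for $x\ge1$. Also $f>1$ for $x<1$. The function $G=f-xH^{-\alpha-1}$ vanishes at $1$, and $G'=(\alpha+1)H^{-\alpha-2}(xH'-H)$. Since $xH'-H$ is nondecreasing for $x>0$ and vanishes at $1$, we get $G\ge0$ for $x>0$.
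\end{proof}

\begin{theorem}\label{main}
Assume {\bf(H1)}, {\bf(H2)} and \eqref{las}. Then every solution of \eqref{eq} with positive initial data converges to $\kappa$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $\alpha=1$, {\bf(H2)} is the condition $Sg\le0$. It holds for every $\alpha$ if $|g'|$ is log-concave. Its constant is nearly optimal when $\alpha$ is close to $1$ (Remark \ref{hopf}).
\item If $\alpha>1$ and $\delta h>\tau_0(\alpha)$, then $\kappa$ is unstable, so the threshold is exact. We do not treat the boundary case $\delta h=\tau_0(\alpha)$.
\end{enumerate}
\end{remark}

By {\bf(H1)}, every positive solution eventually stays in a compact subinterval of $(0,\infty)$. Since $g'<0$, the Poincar\'e--Bendixson theory of Mallet-Paret and Sell \cite[Theorems 2.1 and 7.1]{ms} gives two facts.
\begin{enumerate}
\item[\bf(P1)] An $\omega$-limit set containing no equilibrium is a periodic orbit.
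\item[\bf(P2)] If $x$ is a nonconstant solution of minimal period $T$, then the map $t\mapsto(x(t-h),x(t))$ is one-to-one on $\R/T\mathbb Z$. Moreover, $x$ is strictly increasing on one arc of this circle and strictly decreasing on the other.
\end{enumerate}
Under \eqref{las}, an $\omega$-limit set containing $\kappa$ equals $\{\kappa\}$. It therefore suffices to exclude nonconstant periodic solutions.

Suppose that there is one. Rescale time by $\delta$ and replace $x$ by $1+\zeta(x-\kappa)$, $\zeta\ne0$. This preserves {\bf(H2)} and gives
\begin{equation}\label{n}
x'(t)=-x(t)+f(x(t-\tau)),\qquad \tau=\delta h,\quad f(1)=1,\quad f'(1)=-\alpha .
\end{equation}
Define $a>1$ by $\tau=\tau_0(a)$. Then \eqref{las} says that $\alpha<a$. If $g''(\kappa)\ne0$, choose $\zeta$ so that $f''(1)=\alpha(\alpha+1)$ and apply Lemma \ref{el}. If $g''(\kappa)=0$, then $|f'|\le\alpha$ by {\bf(H2)}, and we take $\zeta$ small. In both cases the range $J$ of the periodic solution lies in $(0,\infty)$, and there is $\bar\alpha$ with
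\begin{equation}\label{E}
f>0,\quad 0<E\le\bar\alpha\ \text{ on }J,\qquad \bar\alpha<\min\{a,\,1.001\alpha\}.
\end{equation}

\section{Proof of Theorem \ref{main}}

Throughout this section, $x$ is a nonconstant solution of \eqref{n} of minimal period $T$, and \eqref{E} holds. We write $\av{\cdot}$ for the mean over a period, $u_\tau(t)=u(t-\tau)$, and
$$
c=\frac1a,\quad \theta_0=\arccos(-c),\quad L=a\tau=\frac{\theta_0}{\sin\theta_0},\quad \omega=\frac{2\pi}T,\quad \theta=\omega\tau .
$$
Evaluating \eqref{n} at the extrema of $x$ shows that $J=[1-m,1+M]$ with $m,M>0$. By {\bf(P2)}, $x-1$ has exactly two zeros per period.

The equation bounds two energies of $x'/x$ from above by quadratic forms in its Fourier coefficients. We will contradict these bounds by lower bounds that do not involve the equation. The cases $a\le2$ and $a>2$ use different energies, and each needs an upper bound for $T$.

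\subsection{Auxiliary results}
Put
$$
v=\frac{x'}x=\operatorname{Re}\sum_{n\ge1}A_ne^{in\omega t},\qquad \rho=1+v=\frac{f(x_\tau)}x>0,\qquad \xi=\ln\rho .
$$
Writing $E$ for $E(x_\tau)$, we have
\begin{equation}\label{v}
\xi'=v'/\rho=-v-Ev_\tau .
\end{equation}
At a maximum of $v$ we have $v=-Ev_\tau<a$, so $\rho<1+a$.

\begin{lemma}\label{basic}
We have
\begin{equation}\label{gp}
\av{\xi'^2}<(a^2-1)\av{v^2},\qquad \sum_{n\ge1}(c+\cos n\theta)|A_n|^2\le0 .
\end{equation}
If $\rho\le5/2$ and $\beta\ge4c(L/\theta)^2$, then also
\begin{equation}\label{up}
\frac2{\omega^2}\av{v'^2/\rho}<\sum_{n\ge1}\Gamma_n|A_n|^2,\qquad \Gamma_n=\frac L\theta\,n\sin n\theta-\beta(c+\cos n\theta).
\end{equation}
\end{lemma}

\begin{proof}
Since $\av{v\xi'}=0$, \eqref{v} gives $\av{v^2}+\av{\xi'^2}=\av{E^2v_\tau^2}<a^2\av{v^2}$ and $\av{Ev_\tau v}=-\av{v^2}$.

Let $D$ be the domain bounded by the Jordan curve $(X,Y)=(x_\tau,x)$. For continuous $\psi$ and $\phi\in C^1$, Green's formula gives
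$$
T\av{\psi(x_\tau)v_\tau\phi(v)}=\pm\iint_D\frac{\psi(X)f(X)}{XY^2}\,\phi'\Big(\frac{f(X)}Y-1\Big)dX\,dY ,
$$
where the sign depends only on the orientation. The choice $\psi=E$, $\phi(v)=v$ shows that the sign is negative. As $f(X)/Y-1$ is monotone in $Y$, its values in $D$ lie in the range of $v$. Hence
\begin{equation}\label{green}
\av{(a-E)v_\tau\phi(v)}\le0\quad\text{if $\phi'\ge0$ on the range of $v$.}
\end{equation}
In particular $\av{v^2+avv_\tau}=\av{(a-E)v_\tau v}\le0$, which is the second inequality in \eqref{gp}.

Now let $v\le3/2$, $b\ge4$ and $\phi(v)=(b-1)v-v^2$. By \eqref{v}, $\av{v'^2/\rho}=-\av{Ev'v_\tau}$, and therefore
$$
-a\av{v'v_\tau}-b\av{v^2+avv_\tau}-\av{v'^2/\rho}=\av{(a-E)E\rho v_\tau^2}-\av{(a-E)v_\tau\phi(v)}>0 .
$$
This is \eqref{up} with $\beta=bc(L/\theta)^2$.
\end{proof}

The next argument refines an inequality of G\'erard and Grellier \cite{gg}. Let $\xi_n$ and $\rho_n$ be the complex Fourier coefficients of $\xi$ and $\rho$, so that $\rho_n=A_n/2$ for $n\ge1$. With $z=e^{i\omega t}$, define
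$$
F=\exp\Big(\frac{\xi_0}2+\sum_{n\ge1}\xi_nz^n\Big)=\sum_{j\ge0}F_jz^j,\qquad t_n=\sum_{j\ge n}|F_j|^2 .
$$

\begin{lemma}\label{hardy}
For $n\ge1$ we have $|\rho_n|^2\le t_n$ and $\sum_{j\ge n}|\rho_j|^2\le(1+a)t_n$. Moreover,
\begin{equation}\label{tn}
\sum_{n\ge1}t_n<\frac{\theta_0}\theta\sum_{n\ge1}|\rho_n|^2 .
\end{equation}
In particular $\theta<\theta_0$ and $T>2\tau$.
\end{lemma}

\begin{proof}
We have $|F|^2=\rho$ and $\av{\rho}=1$. For $j\ge n$, the number $\rho_j$ is the $j$th Fourier coefficient of $\bar F\sum_{i\ge n}F_iz^i$. The first two claims follow from the Cauchy--Schwarz and Bessel inequalities. Next,
$$
\sum_{n\ge1}t_n=\sum_j j|F_j|^2=\av{\bar F\,z\,dF/dz}=\sum_{n\ge1}n\xi_n\bar\rho_n .
$$
So \eqref{tn} follows from Cauchy--Schwarz and \eqref{gp}, because $\sqrt{a^2-1}/\omega=\theta_0/\theta$.
\end{proof}

\subsection{Bounds for the period}

\begin{lemma}\label{three}
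If $a\le2$, then $T\le3\tau$.
\end{lemma}

\begin{proof}
Extend $f$ from $J$ to a $C^1$ function on $(0,\infty)$ with $0<E\le\bar\alpha$ and $\ln f$ bounded. Consider the system
$$
w_j'=-w_j+f(w_{j-1}),\qquad j\in\mathbb Z/3\mathbb Z .
$$
Its equilibrium $w_j=1$ is exponentially stable, since $\alpha<2$. By \cite{msm}, {\bf(P1)} holds for this system, and a periodic orbit projects one-to-one into each plane $(w_{j-1},w_j)$. On such an orbit, the proof of \eqref{green} gives $\av{v_j^2}\le-\bar\alpha\av{v_{j-1}v_j}$ for $v_j=w_j'/w_j$. We now argue as for the secant condition \cite{so}. With $u_j=v_j/\av{v_j^2}^{1/2}$, the three numbers $-\av{u_{j-1}u_j}$ are positive and their product is at least $\bar\alpha^{-3}>1/8$. But their sum is at most $3/2$, since $\av{(u_0+u_1+u_2)^2}\ge0$. This is impossible, so all positive solutions $w$ tend to $1$.

Choose $w$ with $w_0(0),w_1(0)>\max J$ and $0<w_2(0)<\min J$. For a phase $t_0$ put
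$$
D_j(t)=(-1)^je^t\big(x(t+t_0+j\tau)-w_j(t)\big),\qquad 0\le j\le N .
$$
Then $D_j'=k_j(t)D_{j-1}$ for $j\ge1$, with $0\le k_j\le C$. The sequence $D(0)$ has at most $N/3+1$ sign changes.

Suppose that $T>3\tau$. The numbers $x(t)-1$ and $x(t+\tau)-1$ have the same sign on at least a fraction $1-2\tau/T>1/3$ of the period. So there are $\epsilon>0$ and $\vartheta>1/3$ such that, on a fraction $\vartheta$, both also exceed $2\epsilon$ in modulus. Fix $t_1$ with $|w_j(t_1)-1|<\epsilon$ for all $j$. By averaging over $t_0$, for each $N$ there is a phase for which at least $\vartheta N$ pairs $D_j(t_1),D_{j+1}(t_1)$ have opposite signs and moduli greater than $\epsilon$.

Let $\hat D$ solve the same linear system with $\hat D(0)=D(0)$, but with $\hat D_0$ constant. Then $|D_j(t_1)-\hat D_j(t_1)|\le C_1(Ct_1)^j/j!$, uniformly in $N$ and $t_0$. Hence $\hat D(t_1)$ has at least $\vartheta N-O(1)$ sign changes. However, the map $\hat D(0)\mapsto\hat D(t_1)$ is a limit of products of nonnegative bidiagonal matrices, so it does not increase the number of sign changes. For large $N$ this is a contradiction.
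\end{proof}

In the rest of this subsection $a>2$, that is, $0<c<1/2$. The power series of $L=(\pi/2+\arcsin c)/\sqrt{1-c^2}$ has positive coefficients, and $L(1/2)<2.419$. Hence $L$ is convex, and
\begin{equation}\label{L}
L'\ge1,\qquad \pi/2+c\le L\le\pi/2+c+1.4c^2 .
\end{equation}

\begin{lemma}\label{rho}
If $a>2$, then $\rho\le5/2$.
\end{lemma}

\begin{proof}
At a maximum point $t_*$ of $v$ we have $v_\tau<0<v$. So we may assume that $v(0)=0$ and $0<t_*<\tau$. The function $r=1/\rho$ satisfies
$$
r'=1-(1-Ev_\tau)r\ge1-(1+a)r .
$$
For $t\in[0,\tau]$ put $X=e^{(1+a)(t-\tau)}\in[X_0,1]$, where $X_0=e^{-(1+c)L}$. Integrating the last inequality backwards from $0$ gives $-v_\tau\le a(1-X)/(a+X)$. Inserting this in the equation for $r$, we get
$$
\frac{d(Xr)}{dX}\ge\frac1{1+a}+\frac{Xr}{1+cX}\ge\frac{c+Xr}{1+c}.
$$
Thus $Xr+c\ge(X_0+c)e^\Delta$ with $\Delta=(X-X_0)/(1+c)$, and
\begin{equation}\label{quad}
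X(r-0.4)\ge0.6X_0-(0.4-0.6c-X_0)\Delta+\tfrac12(X_0+c)\Delta^2 .
\end{equation}
By \eqref{L},
$$
\ln5-3\ln(1-c)-(1+c)L\ge0.038+0.429c-0.9c^2-0.4c^3+0.75c^4 .
$$
This polynomial is concave on $[0,1/2]$ and positive at both ends. So $X_0\ge(1-c)^3/5$, and five times the right side of \eqref{quad} is at least
$$
0.6(1-c)^3-(1-3c^2+c^3)\Delta+\tfrac12(1+2c)\Delta^2 .
$$
The discriminant is nonpositive, because $1-3c^2+c^3$ is bounded both by $1.2(1-c)$ and by $(1-c)^2(1+2c)$. Hence $r(t_*)\ge0.4$.
\end{proof}

The estimates behind the $3/2$-theorem cannot exclude $x$, but they do force the feedback along $x$ to be fairly strong. Set
$$
k=0.66-0.54c,\quad l_1=1.071+\frac c3,\quad l_2=1.241+\frac c3,\quad Q_+=\frac{Lk}{l_1l_2},\quad Q_-=\frac{\sqrt{LQ_+}}{1.001}.
$$

\begin{lemma}\label{slope}
If $a>2$, then $\tau|f(y)-1|\ge Q_\pm|y-1|$ for $y\in J$ with $\pm(y-1)\ge0$.
\end{lemma}

\begin{proof}
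Let $p=f(1-m)-1$ and $q=1-f(1+M)<1$. Let $\bar q\ge q$, and let $Z\ge0$ be such that $1-f(1+z)\ge\sigma$ and $1+z\in J$ imply $z\ge Z(\sigma)$. We first prove a version of the estimate in \cite[Section 4]{ltt}:
\begin{equation}\label{32}
m\le\int_m^{\bar q}\Big(\frac{e^\tau}{1+Z(\sigma)/\bar q}-1\Big)_+d\sigma .
\end{equation}
At a minimum point $t_*$ of $x$ we have $x_\tau>1$, so we may assume that $x(0)=1$ and $0<t_*<\tau$. With $u=1-f(x_\tau)\le\bar q$, variation of constants gives
$$
m=\int_0^{t_*}e^t(u-m)\,dt\le\int_m^{\bar q}\int_0^\tau e^t\,\mathbf 1_{\{u(t)\ge\sigma\}}\,dt\,d\sigma .
$$
Integrating \eqref{n} backwards gives $x(t-\tau)-1\le\bar q(e^{\tau-t}-1)$. So $u(t)\ge\sigma$ implies $e^t\le e^\tau/(1+Z(\sigma)/\bar q)$, and \eqref{32} follows. The same argument applies at a maximum, with $M,p$ in place of $m,q$.

By \eqref{E}, $f(y)$ lies between $1$ and $y^{-\bar\alpha}$. Take $\bar q=1$ and $Z=(1-\sigma)^{-c}-1$. Then \eqref{32} becomes $1+c(1-e^{-L})\le e^\tau(1-m)^{1+c}$. For $Y=-a\ln(1-m)$, this and Taylor's formula at $L=\pi/2$ give
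$$
(1+c)Y\le L-1+e^{-L}+0.42c\le0.779+1.213c+1.41c^2 ,
$$
so $Y\le0.779+0.76c$. Consequently
$$
\frac{(1-m)^{-a}-1}{am}=\frac{e^Y-1}{Y}\,\frac{cY}{1-e^{-cY}}\le e^{(1+c)Y/2+Y^2/24}\le e^{0.415+0.656c+0.73c^2}\le\frac1k ;
$$
the last step uses $-\ln k\ge0.415+0.818c+0.334c^2+0.182c^3$. Since $y^{-a}$ is convex both in $y$ and in $a$, we obtain
\begin{equation}\label{sec}
f(y)-1\le\frac{\bar\alpha}k(1-y)\ \text{ on }[1-m,1],\qquad 1-f(y)\le\bar\alpha(y-1)\ \text{ on }[1,1+M].
\end{equation}

Next we use \eqref{32} with $Z=ck_*\sigma$. At a minimum we take $\bar q=q$, $k_*=1$, $\lambda=m/q$. At a maximum we take $\bar q=p$, $k_*=k$, $\lambda=M/p$. As $e^\tau\ge1+c$, Cauchy--Schwarz gives in both cases
\begin{equation}\label{lam}
e^{-\tau}\le\int_\lambda^1\frac{d\sigma}{1+ck_*\sigma}\le\frac{1-\lambda}{\sqrt{(1+ck_*)(1+ck_*\lambda)}} .
\end{equation}
The right side decreases in $\lambda$. At $\lambda=cl$ with $l\ge k_*$, its logarithm multiplied by $-1/c$ is at least
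$$
l+\frac{k_*}2+\Big(\frac{l^2+k_*l}2-\frac{k_*^2}4\Big)c+\frac{l^3}3c^2 .
$$
For $(k_*,l)=(1,l_1)$ and $(k_*,l)=(k,l_2)$, expansion and \eqref{L} show that this exceeds $L$ by at least $c(0.13-0.47c+0.43c^2)>0$. Together with \eqref{sec}, this gives
$$
m\le cl_1q,\qquad q\le\bar\alpha M,\qquad M\le cl_2p,\qquad p\le\bar\alpha m/k .
$$
Hence $\tau q/M\ge Q_+$, $\tau p/m\ge L/(l_1l_2)$ and $\tau\bar\alpha\ge\sqrt{LQ_+}$. Since $kl_1l_2\le1$, both $\tau p/m$ and $\tau\alpha$ are at least $Q_-\ge Q_+$.

Finally, $|f'|$ is unimodal by {\bf(H2)}. So is its average $|f(y)-1|/|y-1|$ on each side of $1$. The minimum of this average on each side is therefore attained at an endpoint.
\end{proof}

\begin{lemma}\label{per}
Let $a>2$. If $c\ge c_j$, then $T$ and $\cos\theta$ satisfy the bounds in the row of $c_j$:
$$
\begin{array}{c|cc|cc|cc}
c_j&\tau(c_j)\ge&Q_+(c_j)\ge&r_+&r_-&T/\tau\le&\cos\theta\le\\ \hline
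0&0&0.78&0.87&0.43&5.3&0.38\\
1/6&0.2938&0.687&0.68&0.23&4.91&0.29\\
0.3&0.5898&0.623&0.5&0.1&4.6&0.204\\
0.4&0.8651&0.58&0.37&0.01&4.38&0.14
\end{array}
$$
Moreover $L/\theta\le1.7$, and $L/\theta\le1.49$ if $c\le1/6$.
\end{lemma}

\begin{proof}
Let $T_\pm$ be the lengths of the intervals on which $\pm(x-1)>0$. One of them exceeds $\tau$, because $T>2\tau$. Then so does the other, since $e^t|x-1|$ increases during its first $\tau$ units of time.

Place one of these intervals at $(0,T_\pm)$, and put $z=|x-1|$ and $u=|f(x)-1|$. Then $z'=-z+u_\tau$ on $[0,\tau]$ and $z'=-z-u_\tau$ on $[\tau,T_\pm]$. In particular $z$ decreases after time $\tau$. The same holds in the preceding interval, so $u_\tau$ decreases on $[t_0,\tau]$, where $t_0=(2\tau-T_\mp)_+$. It follows that $z$ is concave from $t_0$ until it begins to decrease. Hence
$$
z(t_0+\sigma\tau)\ge\sigma z(t_0+\tau),\qquad 0\le\sigma\le1 .
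$$

Suppose that $T_\pm>t_0+(2+r)\tau$ with $0<r\le1$. Put
$$
w(\sigma)=e^{\tau(\sigma-1)}z(t_0+\sigma\tau)/z(t_0+\tau).
$$
Then $w(1)=1$ and $w\ge w_0=\sigma e^{\tau(\sigma-1)}$ on $[0,1]$. By Lemma \ref{slope}, $w'(\sigma)\le-Q_\pm e^\tau w(\sigma-1)$ on $[1,2+r]$. The inequalities of Jensen and Chebyshev for the measure $2\sigma\,d\sigma$ give
$$
\int_0^1w_0\ge\tfrac12e^{-\tau/3},\qquad \int_0^1\min(\sigma,r)w_0\ge\Big(r-\frac{r^3}3\Big)\int_0^1w_0 .
$$
Let $0<P\le Q_\pm e^\tau$ and $0<P'\le\frac12Q_\pm e^{2\tau/3}$. Integrating the inequality for $w'$ once, and then twice, we obtain
$$
0<w(2)\le1-P',\qquad w(2)\ge P\int_1^{1+r}w\ge Pr\,w(2)+PP'\Big(r-\frac{r^3}3\Big).
$$
These imply
\begin{equation}\label{lobe}
1-P'-Pr+PP'r^3/3\ge0 .
\end{equation}

The functions $Q_\pm e^{2\tau/3}$ and $Q_\pm e^\tau$ increase with $c$, since by \eqref{L}
$$
\frac d{dc}\ln(Q_+e^{2\tau/3})\ge0.41-(0.82+1.14c)-0.58+\tfrac23(\tfrac\pi2+2c)>0 .
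$$
So for $c\ge c_j$ we may compute $P$ and $P'$ from the tabulated values of $\tau$ and $Q_+$, and from $Q_-(c_j)\ge1.1$. In all eight cases \eqref{lobe} fails at $r=r_\pm$. Thus
$$
T_\pm\le(2\tau-T_\mp)_++(2+r_\pm)\tau ,
$$
which gives $T\le(4+r_++r_-)\tau$. The bounds for $L/\theta$ follow because $L$ is less than $1.763$, $1.967$, $2.163$, $2.419$ at $c=1/6$, $0.3$, $0.4$, $0.5$.
\end{proof}

\subsection{A lower bound for the energy}

The following lemma does not involve the equation. Call $(K_1,\dots,K_5)$ \emph{admissible} if, with $K_n=2.4n-3.6$ for $n\ge6$, we have
$$
\frac2{\omega^2}\Big\langle\frac{v'^2}{1+v}\Big\rangle\ge\sum_{n\ge1}K_n|A_n|^2
$$
for every $C^1$ function $v=\operatorname{Re}\sum_{n\ge1}A_ne^{in\omega t}$ with $-1<v\le3/2$. The admissible vectors form a convex set.

\begin{lemma}\label{fisher}
The following vectors are admissible:
\begin{align*}
C_0&=(1,\ 1.5,\ -2,\ 4.4,\ 8.4),& C_1&=(0,\ 2.65,\ -2,\ 4.4,\ 8.4),\\
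C_2&=(0.68,\ 3.05,\ 0.3,\ -1.5,\ 5.7),& C_3&=(0.15,\ 3.755,\ 0.3,\ -1.5,\ 5.7).
\end{align*}
\end{lemma}

\begin{proof}
We may take $\omega=1$. Averaging $(1+v)(3/2-v)\ge0$ gives $\sum|A_n|^2\le3$. For $\mu,\nu,\gamma\ge0$ let
$$
B_1=\mu A_1,\quad B_2=\nu A_2,\quad B_3=1.2A_3-\gamma A_1A_2,\quad B_n=1.2A_n\ \ (n\ge4).
$$
Write $\operatorname{Re}\sum iB_ne^{int}=U+W$, where $U$ consists of the terms $n=1,2$. Expanding $\av{(v'-\rho(U+W))^2/\rho}\ge0$ and using $\rho=1+v\le5/2$, we get
$$
\av{v'^2/\rho}\ge2\av{v'(U+W)}-\av{U^2}-\av{vU^2}-2\av{vUW}-\tfrac52\av{W^2}.
$$
The cubic terms are
\begin{align*}
2\av{vU^2}&=\operatorname{Re}\big[(\mu\nu-\tfrac12\mu^2)\bar A_1^2A_2-\mu\nu A_1A_2\bar A_3-\tfrac12\nu^2A_2^2\bar A_4\big],\\
4\av{vUW}&=\operatorname{Re}\sum_{j=1,2}\sum_{n\ge3}\big(B_n\bar B_j\bar A_{n-j}-B_nB_j\bar A_{n+j}\big)\\
&=1.2\operatorname{Re}\big[(\mu+\nu)A_1A_2\bar A_3+\nu A_2^2\bar A_4\big]-\gamma(\mu+\nu)|A_1A_2|^2\\
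&\qquad+\gamma\operatorname{Re}\big[A_1A_2(\mu A_1\bar A_4+\nu A_2\bar A_5)\big],
\end{align*}
since the sum telescopes. Therefore
\begin{align*}
2\av{v'^2/\rho}\ge{}&(2\mu-\mu^2)|A_1|^2+(4\nu-\nu^2)|A_2|^2+\sum_{n\ge3}(2.4n-3.6)|A_n|^2\\
&+b_0|A_1A_2|^2-b_1|A_1^2A_2|-b_3|A_1A_2A_3|-b_4|A_2^2A_4|\\
&-\gamma|A_1A_2|\big(\mu|A_1A_4|+\nu|A_2A_5|\big),
\end{align*}
where
$$
b_0=\gamma(\mu+\nu)-\tfrac52\gamma^2,\quad b_1=\mu\nu-\tfrac12\mu^2,\quad b_3=1.2(\mu+\nu)-\mu\nu,\quad b_4=1.2\nu-\tfrac12\nu^2 .
$$
These numbers are nonnegative for the choices below. Put $d_n=2.4n-3.6-K_n$ for $n=3,4,5$. We absorb the terms containing $A_3,A_4,A_5$ in $d_n|A_n|^2$ by completing squares and using $|A_1|^2+|A_2|^2\le3$.

For $C_0$ and $C_1$ take $\gamma=0$ and $\mu=2\nu$, so that $b_0=b_1=0$. Then it suffices that
$$
K_1\le2\mu-\mu^2,\qquad K_2\le4\nu-\nu^2-\tfrac34\max\{b_3^2/d_3,\ b_4^2/d_4\}.
$$
The right sides are $(1,\,1.523\ldots)$ for $\mu=1$ and $(0,\,2.657\ldots)$ for $\mu=2$.

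For $C_2$ and $C_3$ take $\gamma=0.4$ and $\mu=1.2$, and spend half of $d_4$ on each term containing $A_4$. The remaining coefficient of $|A_1A_2|^2$ is
$$
G=b_0-\frac{b_3^2}{4d_3}-\frac{3\gamma^2}4\max\Big\{\frac{2\mu^2}{d_4},\ \frac{\nu^2}{d_5}\Big\},
$$
and we use it to absorb $b_1|A_1^2A_2|$. So it suffices that $G>0$ and
$$
K_1\le0.96-\frac{b_1^2}{4G},\qquad K_2\le4\nu-\nu^2-\frac{3b_4^2}{2d_4}.
$$
For $\nu=1.08$ we get $G=0.303\ldots$ and the bounds $(0.686\ldots,\,3.051\ldots)$. For $\nu=1.6$ we get $G=0.449\ldots$ and $(0.158\ldots,\,3.758\ldots)$.
\end{proof}

\subsection{End of the proof}

Assume first that $a\le2$. By Lemmas \ref{hardy} and \ref{three}, the angles $\sigma=\pi-\theta$ and $\sigma_0=\pi-\theta_0$ satisfy $0<\sigma_0<\sigma\le\pi/3$. Put
$$
B=\frac{\theta_0/\theta-1}{c+\cos\theta}>0,\qquad \eta=B(1+\cos\theta).
$$
Since $y/\sin y$ increases,
$$
\eta=\frac{(\sigma-\sigma_0)\sin^2\frac\sigma2}{\theta\sin\frac{\sigma-\sigma_0}2\sin\frac{\sigma+\sigma_0}2}
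\le\frac\sigma\theta\,\frac{\sin\frac\sigma2}{\sin\frac{\sigma+\sigma_0}2}
\le\frac1{4\sin(\frac\pi6+\frac{\sigma_0}2)}\le\frac1{1+a}.
$$
The last step holds because $4\sin(\frac\pi6+\frac{\sigma_0}2)-1-\sec\sigma_0$ is concave on $[0,\pi/3]$ and nonnegative at both ends.

A convex combination of the two bounds for $t_3$ in Lemma \ref{hardy} now gives $t_3\ge(1-a\eta)|\rho_3|^2+\eta\sum_{n\ge4}|\rho_n|^2$. Hence
$$
\sum_{n\ge1}t_n\ge|\rho_1|^2+|\rho_2|^2+(1-2\eta)|\rho_3|^2+(1+\eta)\sum_{n\ge4}|\rho_n|^2 .
$$
As $\cos\theta\le-1/2$, we have $\cos2\theta\ge\cos\theta$ and $\cos\theta-\cos3\theta\le-3(1+\cos\theta)$. So for every $n$ the coefficient of $|\rho_n|^2$ is at least
$$
1+B(\cos\theta-\cos n\theta)=\theta_0/\theta-B(c+\cos n\theta).
$$
In view of \eqref{gp}, this contradicts \eqref{tn}.

Now let $a>2$. By Lemma \ref{rho}, it suffices to find $\beta\ge4c(L/\theta)^2$ and an admissible vector with $\Gamma_n\le K_n$ for all $n$, since this contradicts \eqref{up}. Put
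$$
s=\cos\theta,\qquad \varepsilon=c+s>0,\qquad S=L\sin\theta/\theta\ge1,\qquad \ell=2L/\pi\le1+1.08c .
$$
Then
\begin{align*}
\Gamma_1&=S-\beta\varepsilon,\qquad \Gamma_2=4Ss+\beta(1-c-2s^2),\\
\Gamma_3&=3S(4s^2-1)+\beta(3s-4s^3-c),\\
\Gamma_4&=16Ss(2s^2-1)-\beta(c+\cos4\theta),\\
\Gamma_5&=5S(16s^4-12s^2+1)-\beta(c+\cos5\theta).
\end{align*}
The derivative of $\sin\theta/\theta$ with respect to $s$ is $(1-\theta\cot\theta)/\theta^2$. It increases with $\theta$, equals $4/\pi^2$ at $\pi/2$, and is less than $0.504$ at $2\pi/3$. Hence
\begin{equation}\label{S}
S\le\ell(1+0.637s)\ \text{ if }s\ge0,\qquad S\le\min\{\ell,\,1+0.504L\varepsilon\}\ \text{ if }s\le0 .
\end{equation}

We will always have $3/2\le\beta\le\max\{3/2,12c\}$. If $A\ge\max\{nL/\theta,7.7\}$, it follows that $\Gamma_n\le\sqrt{A^2+\beta^2}-\beta c\le A+0.15$. By Lemma \ref{per}, $\Gamma_n\le1.7n+0.15\le K_n$ for $n\ge6$. It remains to treat $n\le5$.

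\medskip
\emph{Case 1: $s\le0$.} Here $L/\theta\le1.54$, and we take $\beta=\max\{3/2,10c\}$. Then $\Gamma_5\le7.85$. Since $0.504L\le2\beta/3$, \eqref{S} gives $\Gamma_1\le1$. Since $|s|\le c$,
$$
\Gamma_3\le-3+12s^2-\beta(c+2|s|)\le-3 .
$$
Next, $\cos4\theta-\cos\theta=(1+2s)(1-s)(1-2s-4s^2)\ge2\varepsilon$, so $\Gamma_4\le4.36S-3\beta\varepsilon\le4.36$. Also $\Gamma_2\le\beta(1-c)\le2.5$, and $\Gamma_2\le1.5$ if $c\le0.15$. If $c\ge0.15$, then
$$
1.15\Gamma_1+\Gamma_2\le1.15+11.25c-21.5c^2+(11.5c-4)_+\,c<2.65 .
$$
Thus $(\Gamma_1,\dots,\Gamma_5)$ is dominated by a point of the segment $C_0C_1$.

\medskip
If $s>0$, we take $\beta=3/2$ for $c\le1/6$ and $\beta=12c$ for $c>1/6$. Lemma \ref{per} shows that this is allowed and that $s\le0.38$. By convexity, $\ell\le1+0.74c$ in the first range and $\ell\le0.914+1.26c$ in the second. In both ranges $\cos4\theta\ge0$ and $\cos5\theta\ge0$, so
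\begin{align*}
\Gamma_4&\le-16s(1-2s^2)-1.5(1-8s^2)\le-1.5,\\
\Gamma_5&\le5\ell(1+0.637s)(1-9s^2)_+-\beta c\le5.06\ell-\beta c\le5.7 .
\end{align*}

\emph{Case 2: $s>0$ and $c\le1/6$.} From \eqref{S} we get
$$
\Gamma_1\le1-0.86s,\qquad \Gamma_2\le1.5+4s,\qquad \Gamma_3\le-3+4.5s+12s^2-6s^3 .
$$
The last polynomial is convex on $[0,0.38]$ and less than $0.12$ at $0.38$. So $(\Gamma_1,\dots,\Gamma_5)\le(1-t)C_0+tC_2$ with $t=s/0.38$.

\medskip
\emph{Case 3: $s>0$ and $c>1/6$.} Now $s\le0.29$. We compare with $(1-t)C_0+tC_3$, where $t=\min\{1,\,8.8c\varepsilon\}$. Since $\ell\le1+4.5c^2$ and $0.637\ell\le4.5c$, we have
$$
\Gamma_1\le1-7.5c\varepsilon\le1-0.85t .
$$

Next, $\Gamma_3\le-3+12s^2+36cs-12c^2$. This is at most $39s^2-3<0.3$. It is also at most $-2+2.3\cdot8.8c\varepsilon$, because $12s^2+15.76cs-32.24c^2$ is largest at $(c,s)=(1/6,0.29)$, where it is less than $0.88$. Hence $\Gamma_3\le-2+2.3t$.

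Finally,
$$
\Gamma_2\le4\ell s(1+0.637s)+12c(1-c-2s^2).
$$
The right side increases with $s$ in the ranges given by Lemma \ref{per}. On the $c$-intervals $[1/6,0.3]$, $[0.3,0.4]$, $[0.4,0.5]$ we have $\ell\le1.252$, $1.377$, $1.54$, and so $\Gamma_2\le3.64$, $3.751$, $3.71$ respectively. Moreover, the total coefficient of $s^2$ is negative, so
$$
1.5+2.25\cdot8.8c\varepsilon-\Gamma_2\ge1.5-12c+31.8c^2+(14.76c-3.656)s .
$$
For $c\ge1/6$ this is positive both at $s=0$ and at $s=0.29$. Hence $\Gamma_2\le1.5+2.255t$.

\medskip
In every case we have reached a contradiction. So \eqref{eq} has no nonconstant periodic solution, and Theorem \ref{main} follows. \qed

\section{Applications}

We now apply Theorem \ref{main} to the two models named in the Introduction.

\begin{corollary}\label{cor}
Let $b,\gamma,\delta,h>0$ and $n\ge1$. Consider the equations
\begin{align*}
x'(t)&=-\delta x(t)+\frac b{1+x(t-h)^n},& \alpha&=\frac{n\kappa^n}{1+\kappa^n},\\
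x'(t)&=-\delta x(t)+be^{-\gamma x(t-h)},& \alpha&=\gamma\kappa ,
\end{align*}
where $\kappa$ is the positive equilibrium. For each of them, $\kappa$ attracts all positive solutions whenever the local stability condition \eqref{las} holds.
\end{corollary}

\begin{proof}
For the exponential, $g'g'''=(g'')^2$. For $g=b/(1+x^n)$, the function $|g'|^{-1/(n+1)}$ is a multiple of
$$
\big(x^{(1-n)/2}+x^{(1+n)/2}\big)^{2/(n+1)} .
$$
This is the $\ell^{(n+1)/2}$-norm of the pair of positive convex functions $x^{(1-n)/(1+n)}$ and $x$, so it is convex. Since $\alpha<n$, its power $|g'|^{-1/(\alpha+1)}$ is convex too.
\end{proof}

The proof of Theorem \ref{main} uses $g$ only on an interval that contains $\kappa$ and, eventually, the solution. So it also applies to unimodal feedback once solutions are known to enter the decreasing branch, a reduction studied in \cite{rw,lr}.

\begin{example}
Let $g(x)=bx/(1+x^n)$ with $n>1$, and let $x_c$ be its critical point. For $x>x_c$, the function $1/|g'|$ is a multiple of
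$$
x^n+(2+x_c^n)+(1+x_c^n)^2/(x^n-x_c^n).
$$
So $|g'|^{-1/n}$ is the $\ell^n$-norm of three positive convex functions. Since $\alpha+1<n$, {\bf(H2)} holds on the whole decreasing branch.

Take the classical parameters $\delta=0.1$, $b=0.2$, $n=10$. Then $\kappa=1$ and $\alpha=4$. The function $f=g/\delta$ satisfies $|f'|\le4.05$ and $f\le1.445$, and $x_c<0.803$. Let $\tau=\delta h\le\tau_0(4)=0.4708\ldots$ Positive solutions are bounded and bounded away from zero, so an $\omega$-limit set has a compact range in $(0,\infty)$, whose endpoints $1-m$ and $1+M$ are attained by complete solutions.

Since $f(y)>y$ for $0<y<1$, the proof of \eqref{32} applies to these solutions, and we may increase $\tau$ to $\tau_0(4)$ in it. Then \eqref{lam}, with $ck_*=1/4.05$, gives $\lambda<0.29$. Hence $M\le0.29\cdot0.445$ and $m\le0.29^2\cdot4.05\cdot0.445<0.16$, so $1-m>x_c$.

Therefore the equilibrium attracts all positive solutions for every delay below the Hopf value $h=4.708\ldots$ For comparison, the quadratic frequency criterion gives $h\le4.54$; see \cite{ar} for this and related numerical estimates. We have not verified the reduction to the decreasing branch for all $b$ and $n$.
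\end{example}

\begin{remark}\label{hopf}
The direction of the Hopf bifurcation shows how far {\bf(H2)} could be weakened. (For $\delta=0$ it was computed in \cite{br}.) Write
$$
g(\kappa+y)/\delta=\kappa-\alpha(y+By^2+Cy^3+\cdots),
$$
fix $\tau=\tau_0(a)$, and let $\omega_0=\sqrt{a^2-1}$. The Hopf branch has $\alpha=a(1+a_2\epsilon^2+\cdots)$ and $y=2\epsilon\cos\omega t+\epsilon^2(y_0+2\operatorname{Re}y_2e^{2i\omega t})+\cdots$. Matching harmonics gives
$$
y_0=-\frac{2aB}{1+a},\qquad y_2=-\frac B{1+a}\Big(1-\frac{a(a-1)}{2-a+2i\omega_0}\Big),
$$
and $a_2+3C+2B(y_0+y_2)\in i\big(\tau+(1+i\omega_0)^{-1}\big)\R$. Hence $a_2=2\chi B^2-3C$, where
$$
\chi=\frac{a+2}{a+1}+\frac{2(a-1)^2}{(a+1)(5a-4)}\Big(3-\frac{a+1}{a^2\tau+1}\Big).
$$
If $g'g'''>\chi(g'')^2$ at $\kappa$, then $a_2<0$, and periodic solutions coexist with the stable equilibrium. So the constant in {\bf(H2)} is optimal up to $O((\alpha-1)^2)$. In particular, it cannot be replaced by the Schwarzian value $3/2$ when $\alpha$ is slightly greater than $1$.
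\end{remark}

\end{document}
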